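\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\h}{\mf{h}}
\newcommand{\n}{\mf{n}}
\newcommand{\ga}{\mf{a}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tW}{\widetilde{\mathcal{W}}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\vac}{|0\rangle}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

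\title[Rationality of the principal $\W$-superalgebras $\W_k(\mf{sl}_{m|n})$]
{Rationality of the principal $\W$-superalgebras $\W_k(\mf{sl}_{m|n})$ at admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the admissible levels at which the simple principal $\W$-superalgebra of $\mf{sl}_{m|n}$, $m>n\geq1$, is rational. They are the levels $k=-(m-n)+(m-n)/q$ with $q\geq m$ prime to $m-n$, and they are also the admissible levels at which it is lisse. We classify the simple modules at these levels: there are $\frac1q\binom qm\binom qn$ of them.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g=\mf{sl}_{m|n}$ with $m>n\geq1$, let $f$ be a principal nilpotent element of its even part, and let $k\in\C$. Kac, Roan and Wakimoto \cite{KRW03} attach to these data a vertex superalgebra $\W^k(\g)$, the \emph{principal $\W$-superalgebra}. We write $\W_k(\g)$ for its simple graded quotient. For $\g=\mf{sl}_{2|1}$ it is the $N=2$ superconformal algebra. A basic problem is to find the minimal models of this family, that is, the levels at which $\W_k(\g)$ is rational and lisse.

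For simple Lie algebras, minimal models come from admissible levels. In the principal case this was predicted by Frenkel, Kac and Wakimoto \cite{FKW92} and established by Arakawa \cite{Ara15a,Ara15b}. The extension to other nilpotent elements proposed in \cite{KW08,Ara15a} was obtained in special cases in \cite{Ara13,AvE23,Fas22}, and in general by McRae \cite{McR}.

Much less is known for $\mf{sl}_{m|n}$. Put $h^\vee=m-n$. The level $k$ is (principal) \emph{admissible} if $k+h^\vee=p/q$ with $p,q$ coprime positive integers and $p\geq h^\vee$. It is a \emph{boundary} level if moreover $p=h^\vee$ \cite{KW14,KW17}. Minimal models are known in two families. For $n=1$ they were obtained by Adamovi\'c \cite{Ada01} when $m=2$, and for all $m$ in \cite{CGN21,CL22,CGNS22} through the duality with subregular $\W$-algebras. For $m=n+1$ they come from the identification with Kazama--Suzuki cosets \cite{GL,CKLSS}, whose rationality is proved in \cite{ACL19}. As far as we know, the problem was open for $n\geq2$ and $m\geq n+2$.

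We solve it at all admissible levels and for all $m>n\geq1$.

\begin{MainTheorem}
Let $\g=\mf{sl}_{m|n}$ with $m>n\geq 1$, and let $k=-h^\vee+p/q$ be admissible. The following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $\W_k(\g)$ is rational;
\item $\W_k(\g)$ is lisse;
\item $p=h^\vee$ and $q\geq m$.
\end{enumerate}
When they hold, the simple positive energy $\W_k(\g)$-modules, up to parity, correspond to the pairs of subsets of $\Z/q\Z$ of sizes $m$ and $n$, up to simultaneous translation. Their number is
\[\frac1q\binom qm\binom qn .\]
\end{MainTheorem}

We also exclude every non-critical non-admissible level, except those with $k+h^\vee=p/q$ and $0<p<h^\vee$, which we leave open. For $m=n+1$ there is no such level, so the classification is then complete away from the critical level.

The proof starts from the idea used by Arakawa \cite{Ara13} for the Bershadsky--Polyakov algebra and by Fasquel \cite{Fas22} for $\W_k(\mf{sp}_4,f_{subreg})$. Li's twist $\psi$ by a current \cite{Li97} permutes the simple modules, and following the top components along a $\psi$-orbit leaves only finitely many highest weights. Those papers read the top components from explicit operator product expansions, which are not available here. We apply the twist to the affine superalgebra instead, where top components are governed by odd reflections. At a boundary level, the $\psi^q$-fixed highest weights are cut out by equations of degree at most $q$, and their number is exactly the B\'ezout bound. This equality gives both the lisse property and the absence of self-extensions.

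Sections \ref{sec:va} and \ref{sec:aff} fix the notation. In Sect.~\ref{sec:brst} we show that, up to free fermions, $\W^k(\g)$ is obtained by reducing with respect to the even part of $\g$ only. This lets us use the known results on the reduction functor for Lie algebras. The twist is studied in Sect.~\ref{sec:twist}, and the Main Theorem is proved in Sect.~\ref{sec:proof}.

The affine results of Sect.~\ref{sec:twist} serve only as tools. Modules over simple affine vertex superalgebras at boundary levels were studied earlier by Gorelik and Serganova \cite{GS22} and, for $\mf{sl}_{2|1}$, by Li and Wang \cite{LW}.

\section{Vertex superalgebras}\label{sec:va}

Our vertex superalgebras $V$ are $\Z$-graded by conformal weight. Parity is independent of the weight, and negative weights are allowed. Modules are supermodules, and we identify two modules which differ by a change of parity. If $a\in V$ has weight $\Delta$ we put $a_s=a_{(s+\Delta-1)}$.

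A \emph{positive energy} module is a module $M=\bigoplus_{d\geq0}M(d)$ with $a_sM(d)\subset M(d-s)$. Its lowest nonzero component $M_\tp$ is a module over the Zhu algebra $\Zhu(V)$. The map $M\mapsto M_\tp$ is a bijection on simple objects \cite{Zhu96,DK06}.

We call $V$ \emph{rational} if its positive energy modules are completely reducible, and \emph{lisse} if $R_V=V/V_{(-2)}V$ is finite dimensional. There is a surjection $R_V\to\gr\Zhu(V)$. If $V$ is non-negatively graded with finite dimensional components, either property implies $\dim\Zhu(V)<\infty$ (see \cite{DLM98} for rationality).

The next criterion is standard.

\begin{Lemma}\label{lem:crit}
Let $V=\C\vac\oplus\bigoplus_{d>0}V_d$ be conformal and finitely strongly generated. Assume that
\begin{enumerate}[\upshape(a)]
\item $\Zhu(V)$ is finite dimensional and semisimple;
\item a positive energy module generated by its top component is simple whenever this component is a simple $\Zhu(V)$-module.
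\end{enumerate}
Then $V$ is simple and rational.
\end{Lemma}

\begin{proof}
Simplicity is (b) applied to $V$. Let $M$ have positive energy and let $M^*$ be its graded dual. Let $N\subset M$ and $N'\subset M^*$ be generated by the components of degree $0$. Both are direct sums of simple modules with top in degree $0$. So is $N'^*$, since there are finitely many simple modules and their graded components are finite dimensional.

The natural map $M\to N'^*$ is injective in degree $0$, hence on $N$. Its image is generated in degree $0$, so it equals the image of $N$. Thus $M=N\oplus M_1$, where the kernel $M_1$ lives in degrees $\geq1$. Repeating this with $M_1$, and so on, exhausts $M$.
\end{proof}

Let $F$ be a free fermion algebra with odd generators $b_l,b_l^*$ ($1\leq l\leq r$) of integer weights $1-j_l$ and $j_l$, where $b_l(z)b^*_{l}(w)\sim(z-w)^{-1}$. Its weights are bounded below and its weight spaces are finite dimensional. Every $F$-module is a sum of copies of $F$, and $\Zhu(F)=\End(F_\tp)$. Hence $M\mapsto M\otimes F$ is an equivalence between positive energy modules over $V$ and over $V\otimes F$. The ideals of $V\otimes F$ are the $I\otimes F$ with $I$ an ideal of $V$. Conditions (a) and (b) above, and the lisse property, hold for $V$ if and only if they hold for $V\otimes F$.

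\section{Affine vertex superalgebras and Whittaker modules}\label{sec:aff}

Equip $\g$ with the form $(x|y)=\operatorname{str}(xy)$. Write $\g=\g^-\oplus\ga\oplus\g^+$, where $\g^\pm$ are the two odd blocks and
\[\ga=\mf{sl}_m\oplus\mf{sl}_n\oplus\C J\]
is the even part. We normalize $J$ by $[J,x]=\pm x$ for $x\in\g^\pm$. Eigenvalues of $J$ are called \emph{charges}.

Let $\h\cong\h^*$ be the diagonal Cartan subalgebra, of dimension $\ell=m+n-1$. Let $\n\subset\ga$ be the strictly upper triangular part. The roots of $\g^+$ are $\beta_{ij}=\varepsilon_i-\delta_j$, for $1\leq i\leq m$ and $1\leq j\leq n$. We have
\begin{equation}\label{eq:roots}
(\beta_{ij}|\beta_{i'j'})=\delta_{ii'}-\delta_{jj'},\quad (J|\beta_{ij})=1,\quad \sum_{i,j}\beta_{ij}=-h^\vee J,\quad (J|J)=-\frac{mn}{h^\vee}.
\end{equation}
The $\beta_{ij}$ span the root lattice $Q$. Let $P\supset Q$ be the dual lattice. A weight $\mu$ is determined by the array $(\mu|\beta_{ij})$, and the arrays which occur are those of the form $a_i-a'_j$.

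Consider the Borel subalgebras $\mf b^\pm=\h\oplus\n\oplus\g^\pm$. Unless stated otherwise, highest weights refer to $\mf b^-$, and $\rho\in P$ is its Weyl vector. The Weyl group $W=\mf S_m\times\mf S_n$ acts by $w\cdot\lambda=w(\lambda+\rho)-\rho$. This is also the dot action for $\ga$.

Let $V^k(\g)$ be the universal affine vertex superalgebra, and put $\kappa=k+h^\vee$. We always assume $\kappa\neq0$. Its Zhu algebra is $U(\g)$, and $R_{V^k(\g)}=S(\g)$. Let $L_\g(\lambda)$ be the simple $\g$-module of highest weight $\lambda$, and $L(\lambda)$ the simple $V^k(\g)$-module with top component $L_\g(\lambda)$.

\subsection{Odd reflections}
Write $(i',j')<(i,j)$ if $i'<i$, or if $i'=i$ and $j'>j$. Define a set of pairs $S(\lambda)$ recursively by
\begin{equation}\label{eq:S}
(i,j)\in S(\lambda)\iff(\lambda+\rho|\beta_{ij})=\sum_{\substack{(i',j')\in S(\lambda)\\ (i',j')<(i,j)}}(\beta_{i'j'}|\beta_{ij}).
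\end{equation}
Note that $(i,j)\in S(\lambda)$ forces $(\lambda|\beta_{ij})\in\Z$.

\begin{Lemma}\label{lem:odd}
\begin{enumerate}[\upshape(a)]
\item The $\mf b^+$-highest weight of $L_\g(\lambda)$ is $\lambda+\sum_{(i,j)\notin S(\lambda)}\beta_{ij}$.
\item Let $w$ be a $\mf b^\mp$-highest weight vector in any $\g$-module. Assume that its weight $\mu$ satisfies $(\mu|\beta_{ij})\notin\Z$ for all $i,j$. Then the product of all root vectors of $\g^\pm$ sends $w$ to a $\mf b^\pm$-highest weight vector which generates the same submodule.
\end{enumerate}
\end{Lemma}

\begin{proof}
One passes from $\mf b^-$ to $\mf b^+$ by the odd reflections in the roots $-\beta_{ij}$, in the order $<$. Recall the effect of one reflection \cite[Sect.~1.4]{CW12}. Let $\alpha$ be a simple isotropic root and $w$ a highest weight vector of weight $\mu$. The reflection adds $\alpha$ to the Weyl vector, which is orthogonal to $\alpha$. If $(\mu|\alpha)\neq0$, then $e_{-\alpha}w$ is a highest weight vector for the new Borel subalgebra, and it generates $w$. If $(\mu|\alpha)=0$ and the module is simple, then $w$ remains a highest weight vector. Both assertions follow.
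\end{proof}

\subsection{Whittaker modules}
Take $f\in\ga$ to be the sum of the negative simple root vectors. Let $\chi=(f|\cdot)$ and $\n_\chi=\{y-\chi(y): y\in\n\}$. A module over $\ga$ or $\g$ is \emph{Whittaker} if $\n_\chi$ acts locally nilpotently. We write $\Wh(T)$ for the subspace of $T$ killed by $\n_\chi$.

Let $Z$ be the center of $U(\ga)$. Its characters are indexed by the dot orbits in $\h^*$. We use the following results of Kostant \cite{Kos75,Kos78}.
\begin{enumerate}[(K1)]
\item $\Wh$ is an equivalence from Whittaker $\ga$-modules to $Z$-modules. We let $Y_\lambda$ correspond to the character $\lambda$.
\item The annihilator in $U(\ga)$ of a Whittaker module is generated by its intersection with $Z$.
\item If $E$ is a finite dimensional $\ga$-module, then $\Wh(E\otimes Y_\lambda)$ is finite dimensional. Its $Z$-characters are of the form $\lambda+\nu$, with $\nu$ a weight of $E$.
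\end{enumerate}

Let $Y$ be a simple $\ga$-module, on which $\g^-$ acts by zero. The induced module $\bigwedge\g^+\otimes Y$ has a unique simple quotient $T(Y)$, and $Y$ is the component of lowest charge of $T(Y)$. Put $T_\lambda=T(Y_\lambda)$. Every nonzero $\g$-module has nonzero $\g^-$-invariants. So every simple Whittaker $\g$-module $T$ with $\dim\Wh(T)<\infty$ is a $T_\lambda$, for a unique orbit $W\cdot\lambda$.

Call $\lambda$ \emph{antidominant} if the Verma module of $\ga$ of highest weight $\lambda$ is simple. Each orbit contains such a weight. The following observation is in the spirit of \cite{Let96}.

\begin{Lemma}\label{lem:ann}
If $\lambda$ is antidominant, then $T_\lambda$ and $L_\g(\lambda)$ have the same annihilator.
\end{Lemma}

\begin{proof}
An $\operatorname{ad}J$-stable ideal of $U(\g)$ kills $T(Y)$ if and only if its component of charge zero kills $Y$. This component acts on $Y$ through its projection to $U(\ga)$. So the annihilator of $T(Y)$ depends only on that of $Y$. By (K2) and Duflo's theorem \cite[8.4.3]{Dix}, $Y_\lambda$ has the same annihilator as the Verma module.
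\end{proof}

\section{The BRST reduction and $\W$-superalgebras}\label{sec:brst}

Let $(e,h,f)$ be an $\mf{sl}_2$-triple with $h\in\h$. Put $x_0=h/2$ if $m-n$ is even, and $x_0=(h+J)/2$ otherwise. Then $\operatorname{ad}x_0$ defines a $\Z$-grading $\g=\bigoplus_j\g_j$. It is good for $f$, that is, the centralizer $\g^f$ lies in $\g_{\leq0}$. The even part of $\g_{>0}$ is $\n$.

Let $\mf l$ be a subalgebra with $\n\subset\mf l\subset\g_{>0}$, spanned by root vectors $e_\alpha\in\g_{j_\alpha}$. Its BRST complex $C(\mf l)$ is the tensor product of $V^k(\g)$ with ghosts $\varphi_\alpha,\varphi^\alpha$ of parity opposite to that of $e_\alpha$. The differential is the zero mode of
\[\sd=\sum_\alpha\pm\varphi^\alpha\big(e_\alpha-\chi(e_\alpha)\big)-\tfrac12\sum_{\alpha,\beta,\gamma}\pm c_{\alpha\beta}^\gamma\,\varphi_\gamma\varphi^\alpha\varphi^\beta ,\]
with the signs of \cite{KRW03}. One has $\sd(z)\sd(w)\sim0$. The currents in $\g_j$ are given weight $1-j$, and $\varphi_\alpha,\varphi^\alpha$ weights $1-j_\alpha,j_\alpha$. Put
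\[\W^k(\g)=H^0(C(\g_{>0})),\qquad \tW^k=H^0(C(\n)).\]

\begin{Theorem}[{\cite[Sect.~4]{KW04}}]\label{thm:KW}
The complex $C=C(\g_{>0})$ is freely generated by the $\varphi_\alpha$, the $\sd_{(0)}\varphi_\alpha$, and the generators of a subcomplex $C^-$. The latter is a vertex subalgebra with finitely many generators, all of positive weight, among which are the $\varphi^\alpha$. The cohomology of $C^-$ is $\W^k(\g)$, concentrated in degree $0$. The algebra $\W^k(\g)$ is conformal. It is freely generated by fields of weight $1-j$ indexed by bases of the spaces $\g^f\cap\g_j$.
\end{Theorem}

\subsection{Reduction by the even part}
Let $e_1,\dots,e_r$ be the odd root vectors of $\g_{>0}$, numbered so that their degrees satisfy $j_1\geq\dots\geq j_r$. Let $F$ be the corresponding free fermion algebra of Sect.~\ref{sec:va}. We give $b_l$ the charge of $e_l$, and $b_l^*$ the opposite charge.

An analogue of the next statement for finite $\W$-superalgebras appears in \cite{SX20}. The idea of removing a perturbation of the differential by an automorphism is taken from \cite{ACF22}.

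\begin{Proposition}\label{pro:fact}
There is an isomorphism of vertex superalgebras
\[\tW^k\cong\W^k(\g)\otimes F\]
which preserves weights and charges.
\end{Proposition}

\begin{proof}
Grade $F$ by the \emph{height}, with $b_l$ of height $j_l$ and $b_l^*$ of height $-j_l$. Put $\mf l_i=\n+\C e_1+\dots+\C e_i$. Let $(C_i,\sd_i)$ be its complex, and let $F_i$ be generated by the $b_l,b_l^*$ with $l\leq i$.

\emph{Step 1.} We construct odd elements $\tau_i=\sum_\alpha\varphi^\alpha\otimes\tau_{i,\alpha}\in C_i\otimes F_i$, of weight $1$ and charge $0$, such that:
\begin{itemize}
\item $\tau_{i,\alpha}$ has height $j_\alpha$;
\item $\sd_i+\tau_i$ has trivial OPE with itself;
\item the cohomology of $(\sd_i+\tau_i)_{(0)}$ is isomorphic to that of $C_0$.
\end{itemize}
Take $\tau_0=0$, and suppose that $\tau_{i-1}$ is constructed.

We have $[\mf l_i,\mf l_i]\subset\mf l_{i-1}$ and $[e_i,e_i]=0$. So $\sd_i=\sd_{i-1}+\varphi^i\hat e$, where $\varphi_i,\varphi^i$ are the even ghosts of $e_i$, and $\hat e\in C_{i-1}$ is $\pm e_i$ plus terms bilinear in the ghosts. Sorting $\sd_i(z)\sd_i(w)\sim0$ by degree in $\varphi^i$ gives
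\[\sd_{i-1}(z)\hat e(w)\sim0,\qquad \hat e(z)\hat e(w)\sim0.\]

On the algebra generated by $\varphi_i,\varphi^i,b_i,b_i^*$, the operator $(\varphi^ib_i)_{(0)}$ is a Koszul differential with cohomology $\C$. Hence the zero mode of $\sd_{i-1}+\tau_{i-1}+\varphi^ib_i$ on $C_i\otimes F_i$ has the required cohomology.

The even derivation $X=\pm(b_i^*\hat e)_{(0)}$ kills $\sd_{i-1}$, $\hat e$, $\varphi^i$, $b_i^*$ and $F_{i-1}$. We choose the sign so that $Xb_i=\hat e$. On the currents and the ghosts of $C_{i-1}$ it acts linearly over the differential polynomials in $b_i^*$, up to constant terms, and it shifts $\h$-weights by the root of $e_i$. So $X$ is locally nilpotent and $\exp X$ is an automorphism. It sends $\sd_{i-1}+\tau_{i-1}+\varphi^ib_i$ to $\sd_i+\tau_i$, where
\[\tau_i=\varphi^ib_i+(\exp X)\tau_{i-1}.\]
Finally, $X\varphi^\alpha$ is a combination of terms $b_i^*\varphi^\beta$ with $j_\beta=j_\alpha-j_i$. So $\tau_i$ has the required form.

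\emph{Step 2.} Put $\tau=\tau_r$, $d=(\sd_r)_{(0)}$ and $D=d+\tau_{(0)}$. Since $\tau\in C^-\otimes F$, this subalgebra is $D$-stable. We claim that it has the same cohomology as $C\otimes F$.

We have $D\varphi_\alpha-d\varphi_\alpha\in F$. So the bracket of $D\varphi_\alpha$ with $\varphi_\beta$ equals that of $d\varphi_\alpha$ with $\varphi_\beta$, which is a linear combination of the $\varphi_\gamma$. Applying $D$, we see that the $\varphi_\alpha$ and $D\varphi_\alpha$ span a current algebra. By the PBW theorem, $C\otimes F$ is freely generated by $C^-\otimes F$ over the enveloping algebra of their negative modes. That enveloping algebra has cohomology $\C$, and the claim follows from the K\"unneth formula.

\emph{Step 3.} Let $B\subset C^-\otimes F$ be the part of positive height and charge $0$, and $B_\Delta$ its component of weight $\Delta$. Then $\mathcal L=B_1/\partial B_0$, with the differential $d$ and the $(0)$-th product, is a finite dimensional differential graded Lie superalgebra. The map $\partial$ is injective on $B_0$, and $H^i(B,d)=0$ for $i\neq0$ by Theorem~\ref{thm:KW}. Hence $H^1(\mathcal L)=0$.

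By Step 1, $d\tau+\frac12\tau_{(0)}\tau=0$. So the component of $\tau$ of lowest height is closed in $\mathcal L$, and equals $d\xi$ for some even $\xi$ of cohomological degree $0$. The derivation $\xi_{(0)}$ of $C^-\otimes F$ preserves the finite dimensional weight spaces and raises the height, so it is locally nilpotent. Conjugation by $\exp\xi_{(0)}$ replaces $\tau$ by a solution in $\mathcal L$ of the same equation, whose components all have larger height.

After finitely many steps $D$ becomes $d$. The cohomology of $(C^-\otimes F,d)$ is $\W^k(\g)\otimes F$.
\end{proof}

\begin{Remark}
When $m-n$ is odd, one often defines $\W^k(\g)$ with the Dynkin grading and neutral free fermions. The proof above applies to that complex too, with the neutral fermions included in $C_0$. So the two versions become isomorphic after tensoring with free fermions. We only use the $\Z$-graded version.
\end{Remark}

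\subsection{The reduction functor}
Let $\mathrm{KL}$ be the category of positive energy $V^k(\ga)$-modules with finite dimensional components on which $\h$ acts semisimply. Let $H^\bullet(M)$ be the Drinfeld--Sokolov reduction of $M\in\mathrm{KL}$ with respect to $(\n,\chi)$, and put $H=H^0$. Thus $\tW^k=H(V^k(\g))$ contains $\W_0=H(V^k(\ga))$. The latter is the tensor product of two ordinary principal $\W$-algebras and the Heisenberg algebra generated by $J$.

Let $\mathcal S=f+\ga^e$ be the Kostant slice. For a $U(\ga)$-bimodule $B$ with locally finite adjoint action, put $\sH(B)=\Wh(B/B\n_\chi)$. The functor $\sH$ is exact. So is the restriction to $\mathcal S$ of $\ga$-equivariant $S(\ga)$-modules.

\begin{Theorem}[{\cite{FG10,Ara15a}, \cite[Sects.~7--8]{Ara15b}, \cite[Sect.~7]{Ara07}}]\label{thm:DS}
Let $M\in\mathrm{KL}$.
\begin{enumerate}[\upshape(a)]
\item $H^i(M)=0$ for $i\neq0$. In particular $H$ is exact.
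\item The natural map from $H(M)$ to the restriction of $M/t^{-2}\ga[t^{-1}]M$ to $\mathcal S$ is surjective.
\item $\Zhu(\W_0)\cong Z$, and $\Zhu(H(M))\cong\sH(\Zhu(M))$ naturally, where $\Zhu$ denotes Frenkel--Zhu bimodules.
\item The simple subquotients of a highest weight $\W_0$-module of highest weight $\lambda$ have their highest weights in $W\cdot\lambda+Q$.
\end{enumerate}
\end{Theorem}

The references treat simple Lie algebras. For $\ga$ one reduces one simple factor at a time, and the Heisenberg factor is unaffected. Part (d) is a weak form of the linkage principle. It follows from the theorem of \cite{Ara07} that the ``$-$'' reduction is exact, sends Verma modules to Verma modules, and sends simple modules to simple modules or to zero.

\begin{Corollary}\label{cor:zhu}
Let $V=V^k(\g)/I$ be a graded quotient, possibly with $I=0$, and let $A=\Zhu(V)$. Then
\[R_{H(V)}\cong R_V\otimes_{S(\ga)}\C[\mathcal S],\qquad \Zhu(H(V))\cong\sH(A).\]
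The functor $\Wh$ is an equivalence from Whittaker $A$-modules to $\sH(A)$-modules.
\end{Corollary}

\begin{proof}
Projecting $C(\n)$ to its $C_2$-algebra and to its Zhu algebra gives algebra maps
\[\bar\theta\colon R_{\tW^k}\to S(\g)\otimes_{S(\ga)}\C[\mathcal S],\qquad\theta\colon\Zhu(\tW^k)\to\sH(U(\g)).\]
They are surjective by Theorem~\ref{thm:DS}(b),(c). For the same reason, they send the image of $H(I)$ onto the ideals defined by $I$. Since $H$ is exact, it remains to prove that they are injective.

The target of $\bar\theta$ is free supercommutative on $\ga^f\oplus\g^+\oplus\g^-$, with $\g_j$ in weight $1-j$. By Proposition~\ref{pro:fact}, the source is free on $\g^f$ and the $b_l,b_l^*$. For $j\geq1$ we have $\g_{1-j}/(\g^f\cap\g_{1-j})\cong\g_{-j}\cong\g_j^*$, so the generators have the same weights and parities on both sides. The weight spaces are finite dimensional, hence $\bar\theta$ is bijective.

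For the Kazhdan filtration, $\bar\theta$ factors as $R_{\tW^k}\twoheadrightarrow\gr\Zhu(\tW^k)\to\gr\sH(U(\g))$ followed by an inclusion. So $\gr\theta$ is injective, and so is $\theta$.

Finally, by (K1), $A/A\n_\chi$ is a finitely generated projective generator of the category of Whittaker $A$-modules. Its opposite endomorphism algebra is $\sH(A)$.
\end{proof}

We write $\mathbf L_\lambda$ for the simple $\tW^k$-module with top component $\Wh(T_\lambda)$.

\begin{Proposition}\label{pro:link}
Let $M$ be a positive energy $\tW^k$-module generated by a vector $v\in M_\tp$ on which $Z$ acts by the character $\lambda$. Then every simple graded $\W_0$-subquotient of $M$ has its highest weight in $W\cdot\lambda+Q$.
\end{Proposition}

\begin{proof}
Let $M^\circ$ be the largest graded $\W_0$-submodule of $M$ with this property, and suppose $M^\circ\neq M$. Filter $V^k(\g)$ by the $V^k(\ga)$-submodules generated in degrees $<i$, and apply $H$. This gives an exhaustive filtration $0=U_0\subset U_1\subset\cdots$ of $\tW^k$. Each $U_i/U_{i-1}$ is a quotient of $H(\mathbb V(E_i))$, where $\mathbb V(E_i)$ is the Weyl module of a finite dimensional $\ga$-module $E_i$ with weights in $Q$.

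Let $M_i$ be spanned by the modes of $U_i$ applied to the $\W_0$-module $M'$ generated by $v$. The $M_i$ exhaust $M$. Take the least $i$ with $M_i\not\subset M^\circ$, and put $N=(M_i+M^\circ)/M^\circ$. The vertex operators give a surjective intertwining map from $H(\mathbb V(E_i))\times M'$ to $N$.

Since $M'$ is a highest weight module, the Frenkel--Zhu construction \cite{FZ92} shows that $N_\tp$ is a quotient of
\[\Zhu(H(\mathbb V(E_i)))\otimes_Z\C v=\sH(E_i\otimes U(\ga))\otimes_Z\C v=\Wh(E_i\otimes Y_\lambda).\]
By (K3), $N$ contains a highest weight vector with weight in $\lambda+Q$. By Theorem~\ref{thm:DS}(d), the submodule it generates can be added to $M^\circ$. This contradicts maximality.
\end{proof}

\section{The twist $\psi$-action at boundary levels}\label{sec:twist}

For a module $M$ over a vertex superalgebra containing $J$, let $\psi(M)$ be the module with vertex operators $Y(\Delta(-J,z)a,z)$, where $\Delta$ is Li's operator \cite{Li97}. If $M$ is a module over a quotient algebra, so is $\psi(M)$. For $V^k(\g)$, the action is twisted by
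\[\psi(a_s)=a_{s-\epsilon}-k(J|a)\delta_{s,0}\qquad(a\in\g\text{ of charge }\epsilon).\]
In this section $a_s=a\otimes t^s$, and $V^k(\g)$ has its usual grading.

Call a weight vector of $M$ \emph{$s$-primitive} if it is a highest weight vector of $\psi^s(M)$. A vector is $(s+1)$-primitive exactly when, in $\psi^s(M)$, it is killed by the positive modes and is $\mf b^+$-highest. So Lemma~\ref{lem:odd}(a) and \eqref{eq:roots} give
\begin{equation}\label{eq:Psi}
\psi(L(\lambda))\cong L(\Psi\lambda),\qquad\Psi\lambda=\lambda-\kappa J-\sum_{(i,j)\in S(\lambda)}\beta_{ij}.
\end{equation}

In the rest of this section, $\kappa=h^\vee/q$ with $q\geq2$ prime to $h^\vee$. We put
\[\Sigma=\{\lambda\in\h^*:\Psi^q\lambda=\lambda\},\qquad\Sigma^\circ=\{\lambda\in\Sigma:(\lambda|\alpha)\notin\Z\text{ for all even roots }\alpha\}.\]

\begin{Proposition}\label{pro:Sigma}
\begin{enumerate}[\upshape(a)]
\item Reduction modulo $P$ is a bijection $\Sigma\to\frac1qP/P$. In particular $|\Sigma|=q^\ell$.
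\item We have $W\cdot\lambda\subset\Sigma$ if and only if $\lambda\in\Sigma^\circ$.
\item $\Sigma^\circ/W$ is in bijection with the pairs of subsets of $\Z/q\Z$ of sizes $m$ and $n$, up to simultaneous translation. It has $\frac1q\binom qm\binom qn$ elements.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Put $c_{ij}=(\lambda+\rho|\beta_{ij})$. Say that $(i,j)$ \emph{collides at time $s$}, where $0\leq s<q$, if $(i,j)\in S(\Psi^s\lambda)$. This requires $c_{ij}-s\kappa\in\Z$, so each pair collides at most once. By \eqref{eq:roots} and \eqref{eq:Psi}, $\Psi^q\lambda-\lambda$ is the sum of the $\beta_{ij}$ over the pairs which never collide. Hence $\lambda\in\Sigma$ if and only if every pair collides. In particular $\Sigma\subset\frac1qP$.

A class in $\frac1qP/P$ is given by congruences $c_{ij}\equiv(r_i-r'_j)\kappa\pmod\Z$. Here $r_i,r'_j\in\Z/q\Z$ are defined up to a simultaneous translation. Fix such a class. The pair $(i,j)$ can only collide at the time $s_{ij}\equiv r_i-r'_j$. Order the pairs by $s_{ij}$, break ties with $<$, and call this order $\prec$. By \eqref{eq:S} and induction along $\prec$, all pairs collide if and only if
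\begin{equation}\label{eq:coll}
c_{ij}=s_{ij}\kappa+\#\{j':(i,j')\prec(i,j)\}-\#\{i':(i',j)\prec(i,j)\}\quad\text{for all }i,j.
\end{equation}
So the class contains at most one element of $\Sigma$.

For existence, we must see that the right-hand side of \eqref{eq:coll} has the form $a_i-a'_j$. On the circle $\mathbb R/q\Z$, mark the points
\[\xi_i=r_i+i\epsilon,\qquad\eta_j=r'_j-(n+1-j)\epsilon,\]
with $\epsilon>0$ small. Let $\nu$ be the signed measure with mass $-1$ at each $\xi_i$, mass $1$ at each $\eta_j$, and mass $\kappa$ at each point of $\frac12+\Z$. The right-hand side of \eqref{eq:coll} is the mass of the positively oriented open arc from $\eta_j$ to $\xi_i$. The total mass is $-m+n+q\kappa=0$. So $\nu$ has a primitive on the circle, and the array has the required form.

(b) A weight $\lambda\in\Sigma$ lies in $\Sigma^\circ$ exactly when the $r_i$ are distinct and the $r'_j$ are distinct. In that case no tie occurs within a row or a column. So \eqref{eq:coll} is $W$-equivariant and $W\cdot\lambda\subset\Sigma$.

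Suppose instead that $r_i=r_{i'}$ with $i\neq i'$. By \eqref{eq:coll}, $c_{ij}-c_{i'j}$ is a nonzero integer. The reflection in $\varepsilon_i-\varepsilon_{i'}$ then sends $\lambda$ to a different weight in the same class, which is not in $\Sigma$ by (a). The case $r'_j=r'_{j'}$ is similar.

(c) The bijection follows from (a) and (b). A translation of order $d$ which preserves both subsets has $d$ dividing $q$, $m$ and $n$. So $d=1$, and the translations act freely.
\end{proof}

Next we construct a quotient of $V^k(\g)$ whose highest weights are the elements of $\Sigma$. For a basis $\{x\}$ of $\g^+$, put
\[\Omega=\prod_{s=1}^{q-1}\prod_{x}x_{-s}\vac,\qquad K=\textstyle\bigwedge(\g^+t^{-q})\,\Omega,\qquad K'=\bigwedge^{\geq1}(\g^+t^{-q})\,\Omega .\]
By the PBW theorem, $K$ is the component of $V^k(\g)$ on which $L_0-qJ_0$ is minimal. So it is the top component of $\psi^q(V^k(\g))$.

The vector $\Omega$ has $\h$-weight $-(q-1)h^\vee J=qkJ$. Thus $\ga\oplus\g^-$ kills $\Omega$ in the twisted action. Hence $K$ is the $\g$-module induced from the trivial module of $\ga\oplus\g^-$, and $K'$ is a submodule with $K/K'=\C$.

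Let $I$ be the ideal of $V^k(\g)$ generated by $K'$, and put
\[V=V^k(\g)/I,\qquad A=\Zhu(V).\]
Relations of this shape are known for the $N=2$ minimal models \cite{FST01}.

\begin{Lemma}\label{lem:sing}
The vector $\Omega$ generates $V^k(\g)$. The ideal $I$ is generated by a vector $v$ of weight $q$ which is killed by all positive modes.
\end{Lemma}

\begin{proof}
For $0<s<q$, the $\h$-weights $\mu$ of $\psi^s(V^k(\g))$ satisfy $(\mu|\beta_{ij})\in\Z-s\kappa$, so Lemma~\ref{lem:odd}(b) applies. Therefore $\prod_xx_{-s}$ sends an $s$-primitive vector to an $(s+1)$-primitive vector generating the same submodule. The product $\prod_yy_s$ over a basis of $\g^-$ does the same in the opposite direction.

The vacuum is $1$-primitive, so $\Omega$ generates $V^k(\g)$. The module $K'$ is generated by the $q$-primitive vector $(e_{\beta_{1n}})_{-q}\Omega$. Going back from $s=q$ to $s=1$ gives a $1$-primitive generator $v$ of $I$. The modes $y_s$ lower the weight by exactly the weight of $\Omega$, so $v$ has weight $q$.
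\end{proof}

\begin{Proposition}\label{pro:period}
$L(\lambda)$ is a $V$-module if and only if $\lambda\in\Sigma$.
\end{Proposition}

\begin{proof}
Put $M=L(\lambda)$. Let $T$ and $T'$ be the top components of $M$ and $\psi^q(M)$, and let $\pi$ be the projection onto $T'$.

Let $a\in\g$ have charge $\epsilon$, put $r=-\epsilon q$, and let $w\in K$. Then $a_{r+j}w=0$ for $j>0$. So the Borcherds identity gives, for all $s\in\Z$,
\begin{equation}\label{eq:bor}
z^s(a_rw)(z)=\sum_{j\geq0}\binom rj\Big((-z)^ja_{r+s-j}\,w(z)-(-1)^{|a||w|}(-z)^{r-j}\,w(z)\,a_{s+j}\Big).
\end{equation}
Here $a_{r+s-j}$ acts on $\psi^q(M)$ as a mode of index $s-j$.

For homogeneous $w\in K$ and $t\in T$, the series $\pi\,w(z)t$ is a monomial in $z$. Let $\Phi(w\otimes t)$ be its value at $z=-1$. Taking $s=0$ in \eqref{eq:bor} shows that $\Phi\colon K\otimes T\to T'$ is a $\g$-homomorphism.

\emph{Claim: if $\Phi$ vanishes on $K''\otimes T$ for a submodule $K''\subset K$, then $K''$ acts by zero on $M$.}

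Let $N$ be the span of the coefficients of all $w(z)t$, with $w\in K''$ and $t\in M$. For $s<0$, \eqref{eq:bor} expresses $\pi\,w(z)a_st$ through terms $\pi\,w'(z)t'$ with $w'\in K''$ and $\deg t'<\deg a_st$. By induction on the degree, $\pi N=0$.

Suppose $N\neq0$, and let $d>0$ be its lowest degree in $\psi^q(M)$. Take $s>0$ and project \eqref{eq:bor} to degree $d-s$. Only the first term with $j=0$ can survive, so $a_{r+s}$ kills $N(d)$. Thus $N(d)$ is killed by all positive modes of the simple module $\psi^q(M)$. This is impossible for $d>0$, and the claim follows.

Since $\Omega$ generates $V^k(\g)$, the claim shows that $\Phi\neq0$. If $M$ is a $V$-module, then $\Phi$ factors through a nonzero map $T\to T'$. Hence $T\cong T'$ and $\lambda\in\Sigma$.

Conversely, suppose that $T\cong T'$. Then $\Hom_\g(K\otimes T,T')=\End_{\ga\oplus\g^-}(T)$. This space is one dimensional, because $T$ is generated over $\ga\oplus\g^-$ by its $\mf b^+$-highest weight line. It is spanned by the map induced by $K\to\C$. So $\Phi(K'\otimes T)=0$, and $M$ is a $V$-module by the claim.
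\end{proof}

Let $\mathcal R\subset U(\g)$ be the image of $U(\g)v$ in the Zhu algebra. It is $\operatorname{ad}\g$-stable, lies in PBW degree $\leq q$, and $A=U(\g)/(\mathcal R)$ by \cite{FZ92}. For $y\in U(\g)$ of $\h$-weight zero, let $p_y(\lambda)$ be the scalar by which $y$ acts on a highest weight vector of weight $\lambda$.

\begin{Proposition}\label{pro:bez}
\begin{enumerate}[\upshape(a)]
\item The polynomials $p_y$, for $y\in\mathcal R$ of weight zero, generate the ideal of the reduced set $\Sigma$.
\item The support of the $S(\ga)$-module $R_V$ lies in the nilpotent cone of $\ga$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $\mathcal R$ is $\operatorname{ad}\g$-stable, it kills $L_\g(\lambda)$ if and only if all these polynomials vanish at $\lambda$. By Proposition~\ref{pro:period}, their zero set is $\Sigma$. So $\ell$ generic linear combinations $p_1,\dots,p_\ell$ of them have a finite zero set containing $\Sigma$.

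Homogenize the $p_i$ to degree $q$. The intersection of the resulting hypersurfaces in $\mathbb P^\ell$ has at most $q^\ell$ irreducible components \cite[Example 12.3.1]{Ful}. The $q^\ell$ points of $\Sigma$ are isolated in it, so there is no other component. By B\'ezout's theorem, each of these points has multiplicity one. This proves (a). It also shows that the degree $q$ parts of the $p_i$ have no common zero except $0$.

These degree $q$ parts are the restrictions to $\h^*$ of the images in $S(\g)$ of vectors of $I$ of weight $q$. The odd elements of $S(\g)$ generate a nilpotent ideal. So the support of $R_V$ meets $\h^*$ only in $0$. It is closed and stable under the adjoint group of $\ga$, hence it contains the semisimple part of each of its points. This proves (b).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Sufficiency}
Let $\kappa=h^\vee/q$ with $q\geq m$ prime to $h^\vee$, and keep the notation of Sect.~\ref{sec:twist}. By Proposition~\ref{pro:fact} and the exactness of $H$, we have
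\[H(V)\cong\W'\otimes F\]
for a graded quotient $\W'$ of $\W^k(\g)$.

The slice $\mathcal S$ meets the nilpotent cone only in $f$, and $R_V$ is finitely generated over $S(\ga)$. By Corollary~\ref{cor:zhu} and Proposition~\ref{pro:bez}(b), $H(V)$ is lisse. In particular $\Zhu(H(V))=\sH(A)$ is finite dimensional.

\begin{Proposition}\label{pro:ss}
The algebra $\sH(A)$ is semisimple. Its simple modules are the $\Wh(T_\lambda)$ with $\lambda\in\Sigma^\circ/W$.
\end{Proposition}

\begin{proof}
Let $T$ be a Whittaker $A$-module of finite length. Let $\mf q$ be the annihilator in $Z$ of the Whittaker $\ga$-module $T^{\g^-}$.

Take $y\in\mathcal R$ of weight zero, and write $y\in y'+U(\g)\g^-$ with $y'\in U(\ga)$. Then $y'$ kills $T^{\g^-}$, so $y'\in U(\ga)\mf q$ by (K2). Hence $p_y=p_{y'}\in\mf q\,\C[\h^*]$, where $Z$ is identified with the dot invariants in $\C[\h^*]$.

By Proposition~\ref{pro:bez}(a), $\C[\h^*]/\mf q\,\C[\h^*]$ is a quotient of the algebra of functions on $\Sigma$. It contains $Z/\mf q$, since $\C[\h^*]$ is free over $Z$. So $Z/\mf q$ is reduced, and its points are dot orbits contained in $\Sigma$. By (K1) and Proposition~\ref{pro:Sigma}(b),
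\begin{equation}\label{eq:inv}
T^{\g^-}\text{ is a direct sum of modules }Y_\lambda\text{ with }\lambda\in\Sigma^\circ.
\end{equation}
In particular, every simple Whittaker $A$-module is a $T_\lambda$ with $\lambda\in\Sigma^\circ$. Conversely, every $\lambda\in\Sigma^\circ$ is antidominant. So $T_\lambda$ is an $A$-module by Lemma~\ref{lem:ann} and Proposition~\ref{pro:period}.

Now consider an extension $0\to T_\mu\to T\to T_\lambda\to0$ with $\lambda,\mu\in\Sigma^\circ$. By (K3), the generalized $Z$-eigenspaces of $T$ with characters in a given class $W\cdot\nu+Q$ add up to a $\g$-submodule. So the extension splits unless $\mu\in W\cdot\lambda+Q$. In that case $\mu\in W\cdot\lambda$, by Proposition~\ref{pro:Sigma}(a),(b).

It remains to treat $\mu=\lambda$. The lowest generalized $J$-eigenspace of $T$ is killed by $\g^-$, so it is a sum of two copies of $Y_\lambda$ by \eqref{eq:inv}. Choose a copy which does not lie in the submodule $T_\mu$. It is the component of lowest charge of the submodule it generates. That submodule therefore does not contain $T_\mu$, and it splits the extension.
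\end{proof}

Since $q\geq m$, the set $\Sigma^\circ$ is not empty. Hence $\W'\neq0$.

We check condition (b) of Lemma~\ref{lem:crit}. Let $M$ be a positive energy $H(V)$-module generated by $M(0)=\Wh(T_\lambda)$. Suppose that it has a nonzero graded submodule whose lowest degree is $d>0$. The top component of this submodule contains some $\Wh(T_\mu)$ with $\mu\in\Sigma^\circ$. So $M$ contains a highest weight vector for $\W_0$ of weight $\mu$.

By Proposition~\ref{pro:link}, $\mu\in W\cdot\lambda+Q$. As above, this gives $T_\mu\cong T_\lambda$. But the eigenvalues of $L_0$ on these two Zhu modules differ by $d$, a contradiction. So $M$ is simple.

By Lemma~\ref{lem:crit} and the remarks following it, $\W'$ is simple, rational and lisse. In particular $\W'=\W_k(\g)$. Its simple modules are the $M$ with $M\otimes F\cong\mathbf L_\lambda$ for $\lambda\in\Sigma^\circ/W$, and Proposition~\ref{pro:Sigma}(c) counts them. This proves that (c) implies (a) and (b), together with the classification.

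\subsection{Necessity}
Each of (a) and (b) implies that $\Zhu(\W_k(\g))$ is finite dimensional. So the next statement completes the proof of the Main Theorem.

\begin{Proposition}\label{pro:nec}
Let $k$ be any non-critical level such that $\Zhu(\W_k(\g))$ is finite dimensional. Then $\kappa=p/q$ with $p,q$ coprime positive integers and $p\leq h^\vee$. If $p=h^\vee$, then $q\geq m$.
\end{Proposition}

\begin{proof}
The quotient $\W_k(\g)\otimes F$ of $\tW^k$ has finitely many simple positive energy modules. Each of them is an $\mathbf L_\lambda$, and we take $\lambda$ antidominant. We first compute $\psi(\mathbf L_\lambda)$.

By Lemmas \ref{lem:odd}(a) and \ref{lem:ann}, the largest eigenvalue of $J$ on $T_\lambda$ is $\lambda(J)+mn-|S(\lambda)|$. Let $w\in\Wh(T_\lambda)$ be a $Z$-eigenvector with this eigenvalue. By (K3), its character lies in $W\cdot\lambda+Q$.

The module $\mathbf L_\lambda$ is spanned by products of modes $a_{-s}$, $s\geq1$, applied to its top component. Here $a$ runs over the generators of $\W^k(\g)$ and $F$, whose charges are $0$ or $\pm1$. The grading of $\psi(\mathbf L_\lambda)$ is the old grading minus the charge. So $\psi(\mathbf L_\lambda)$ has positive energy, and $w$ is a vector of lowest charge in its top component.

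The twist shifts $J_0$ by $-k(J|J)$ and leaves the other two factors of $\W_0$ unchanged. By \eqref{eq:roots}, $\psi(\mathbf L_\lambda)\cong\mathbf L_{\lambda'}$ with
\[\lambda'\in W\cdot(\lambda-\kappa J)+Q,\qquad\lambda'(J)=\lambda(J)+\frac{mn\kappa}{h^\vee}-|S(\lambda)|.\]

Write $\psi^s(\mathbf L_\lambda)=\mathbf L_{\lambda_s}$ with $\lambda_s$ antidominant. The numbers $\lambda_s(J)$ take finitely many values. So the mean value of $|S(\lambda_s)|$ over $s\geq0$ exists and equals $mn\kappa/h^\vee\neq0$.

Call a pair $(i,j)$ \emph{integral} for $\mu$ if $(\mu|\beta_{ij})\in\Z$. Then $|S(\lambda_s)|$ is at most the number of integral pairs for $\lambda_s$, which is
\[t_s=\#\{(i,j):(\lambda|\beta_{ij})-s\kappa\in\Z\}.\]
The mean value of $t_s$ is $0$ if $\kappa$ is not rational. It is at most $mn/q$ if $\kappa$ has denominator $q$. Hence $\kappa=p/q$ with $0<p\leq h^\vee$.

Suppose now that $p=h^\vee$ and $q<m$. The two mean values are then equal, and $\lambda\in\frac1qP$. So two rows of the array $(\lambda|\beta_{ij})$ are congruent modulo $\Z$. Hence, for all $s$ in some residue class modulo $q$, the weight $\lambda_s$ has two integral pairs $(i,j)$ and $(i',j)$ with $i<i'$.

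If $S(\lambda_s)$ contained all integral pairs, \eqref{eq:S} would give
\[(\lambda_s+\rho|\varepsilon_i-\varepsilon_{i'})=\#\{i'':i\leq i''<i',\ (i'',j)\text{ is integral}\}\in\Z_{>0}.\]
This contradicts antidominance. So $|S(\lambda_s)|<t_s$ on a whole residue class, and the two mean values differ. This contradiction finishes the proof.
\end{proof}

\begin{Example}
For $\mf{sl}_{2|1}$ and $k=-1+1/q$ we find $\binom q2$ simple modules, the known number for the $N=2$ minimal model of central charge $3-6/q$. For $\mf{sl}_{m|1}$ we find $\binom qm$. For $\mf{sl}_{n+1|n}$ we find the Narayana numbers $\frac1q\binom q{n+1}\binom qn$.

The smallest superalgebra outside these families is $\mf{sl}_{4|2}$. Its admissible rational levels are $k=-2+2/q$ with $q\geq5$ odd. There are $10$ simple modules for $q=5$, and $105$ for $q=7$.
\end{Example}

\end{document}
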